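\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}

\begin{document}

\title[Lower bounds on the $L^1$ norms of eigenfunctions]
{Lower bounds on the $L^1$ norms of eigenfunctions\\ of negatively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for almost every negatively curved metric in any conformal class on a closed surface, all normalized eigenfunctions satisfy $|e_\la|\le\la^\e$ outside a set carrying $o(1)$ of their $L^2$ mass. The lower bound $\la^{-1/4}$ of Sogge and Zelditch for $\|e_\la\|_{L^1}$ therefore improves to $\la^{-\e}$, and the integral of $|\nabla e_\la|$ over the nodal set has the conjectured exponent.
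\end{abstract}

\maketitle

Suppose that $M$ is a closed connected surface with a smooth Riemannian metric, and denote by $e_\la$ a real eigenfunction of frequency $\la$, so that
$$-\Delta e_\la=\la^2e_\la,\qquad \|e_\la\|_{L^2}=1 .$$
In \cite{SZ1,SZ2}, Sogge and Zelditch studied its nodal set $Z_\la$ through a variant of an identity of Dong \cite{Dong},
\begin{equation}\label{identity}
\int_M|e_\la|\,(\Delta+\la^2)f\,dV=2\int_{Z_\la}f\,|\nabla e_\la|\,dS,\qquad f\in C^\infty(M),
\end{equation}
and they established the lower bound
\begin{equation}\label{quarter}
\la^{-1/4}\lesssim\|e_\la\|_{L^1}.
\end{equation}
The length of $Z_\la$ can be estimated in other ways. It is $\gtrsim\la$ by \cite{Bruning} (see \cite{Logunov} for higher dimensions), and the matching upper bound on smooth surfaces is the subject of the recent preprint \cite{OpenAI}. These results do not determine the size of the two sides of \eqref{identity}, since they also count nodal lines in regions where $e_\la$ is negligibly small. That size depends on how the mass of $e_\la$ is spread at the scale of the wavelength.

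Gaussian beams on the round sphere saturate \eqref{quarter}. In negative curvature, on the other hand, Berry's random wave model \cite{Berry1} predicts $\|e_\la\|_{L^1}\approx1$, and in constant negative curvature Iwaniec and Sarnak \cite{IS} conjectured that $\|e_\la\|_{L^\infty}\lesssim_\e\la^\e$. As far as we know, the published improvements of \eqref{quarter} in negative curvature are by powers of $\log\la$ \cite{BS2,HuangSogge}, except for Hecke eigenfunctions on arithmetic surfaces (see \cite{HK}). Equidistribution at a fixed scale, even quantum unique ergodicity, does not settle the question. It is compatible with all of the mass lying on a set of area $\la^{-c}$.

The purpose of this paper is to reach the conjectured exponent for almost every metric. Fix any smooth metric $g$ on $M$, with a real orthonormal basis of eigenfunctions $\psi_0,\psi_1,\dots$ ordered by eigenvalue. Let $\sigma_j>0$ satisfy
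\begin{equation}\label{sigma}
\sigma_j=O(j^{-N})\quad\text{and}\quad\log(1/\sigma_j)=O(j^{1/N})\quad\text{for every }N,
\end{equation}
for instance $\sigma_j=c\exp(-\log^2(j+1))$. With independent standard Gaussians $\omega_j$, put
$$\phi=\sum_j\sigma_j\omega_j\psi_j,\qquad g_\phi=e^{2\phi}g .$$
The function $\phi$ is almost surely smooth, and its law gives positive measure to every nonempty open subset of $C^\infty(M)$.

\begin{theorem}\label{main}
With probability one, if $g_\phi$ has negative curvature, then for every $\e>0$ its eigenfunctions satisfy
\begin{equation}\label{tail}
\int_{\{|e_\la|\ge\la^\e\}}e_\la^2\,dV\to0\qquad\text{as }\la\to\infty .
\end{equation}
\end{theorem}

No subsequence of eigenfunctions is removed. An equivalent statement is that, for every $\e>0$, sets of area $\la^{-\e}$ carry $o(1)$ of the mass. The metrics with this property are in particular $C^\infty$ dense among all negatively curved metrics on $M$.

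\begin{corollary}\label{cor}
For these metrics, if $\mathcal O\subset M$ is open and nonempty, $\e>0$ and $\la$ is large, then
$$\la^{-\e}\le\int_{\mathcal O}|e_\la|\,dV\qquad\text{and}\qquad\la^{2-\e}\le\int_{Z_\la\cap\mathcal O}|\nabla e_\la|\,dS .$$
\end{corollary}

Both exponents are optimal, as the integrals are $O(1)$ and $O(\la^2)$. To deduce the corollary, recall from \cite{DJN} that on a negatively curved surface $\int_{\mathcal O}e_\la^2\,dV\ge c_{\mathcal O}>0$ for all eigenfunctions (pass to the orientation cover if necessary). So \eqref{tail} gives $\int_{\mathcal O}|e_\la|\,dV\ge\la^{-\e}(c_{\mathcal O}-o(1))$, with $\e$ arbitrary. For the second bound, apply \eqref{identity} to a bump function supported in $\mathcal O$. The term containing $\Delta f$ is $O(1)$.

One can combine Corollary \ref{cor} with the bounds $\int_{Z_\la}|\nabla e_\la|^2dS\lesssim\la^3$ of \cite{HezariSogge} and $|Z_\la|\lesssim\la$ of \cite{OpenAI}. It follows that the part of $Z_\la\cap\mathcal O$ on which $\la^{1-\e}\le|\nabla e_\la|\le\la^{1+\e}$ has length at least $\la^{1-\e}$. Indeed, the rest of $Z_\la$ contributes $O(\la^{2-\e})$ to the nodal integral, and the Cauchy--Schwarz inequality applies to what remains. Nothing else in this paper depends on \cite{OpenAI}.

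\medskip

Theorem \ref{main} is a consequence of two propositions. At scale $r$ there are about $r^{-2}$ geodesic tubes in phase space. The first proposition says that $e_\la$ is nearly bounded in $L^4$ once we remove the tubes whose mass is much larger than $r$. There are far fewer than $r^{-1}$ of these. The second says that, for most metrics, a wave cannot return repeatedly to any such small family of tubes. We need some notation to state them.

Up to an event of arbitrarily small probability, the $\phi$ for which $g_\phi$ is negatively curved lie in a closed set $\mathcal G\subset C^\infty(M)$ on which every $C^l$ norm is bounded and the curvature is at most $-2\kappa^2<0$. We fix $\mathcal G$, and a number $0<\iota<1$ smaller than $1/20$ of the injectivity radii of these metrics. Let $1/h$ be a large integer, let $A$ be a large constant, and put
$$L=\log(1/h),\qquad n=\lceil L^A\rceil,\qquad V=n\sum_{j=0}^n\xi_j\psi_j,$$
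where $\xi$ is a standard Gaussian vector in $\R^{n+1}$. By \eqref{sigma} we have $hn\le\sigma_j$ for $j\le n$. Hence $\phi$ has the law of $\phi_0+hV$, for a Gaussian function $\phi_0$ independent of $\xi$. The event $|\xi|>n$ has probability $O(h^2)$, and for each $l$
\begin{equation}\label{Vbound}
\|V\|_{C^l}\le L^{O(1)}|\xi|,\qquad\xi\in\mathbb C^{n+1}.
\end{equation}

We condition on $\phi_0$ and regard $g_0=g_{\phi_0}$ as the background metric. Only those $\phi_0$ matter for which $\phi_0+hV\in\mathcal G$ for some $|\xi|\le n$. By \eqref{Vbound} they approach $\mathcal G$ in every $C^l$ norm as $h\to0$. So $g_0$ has curvature at most $-\kappa^2$, and all of our estimates will be uniform in $\phi_0$. Implicit constants, and the exponents in $L^{O(1)}$, may depend on $\mathcal G$ and on the fixed parameters but not on $h$, which is always assumed small.

From now on distances, geodesics, norms and $\Delta$ refer to $g_0$. By $e_\la$ we mean a real eigenfunction of the metric $e^{2hV}g_0$, with $|\xi|\le n$ and $1/h\le\la\le1/h+1$, rescaled so that $\|e_\la\|_{L^2}=1$. It solves $-\Delta e_\la=\la^2e^{2hV}e_\la$. Therefore, if
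$$H=-\tfrac h2(\Delta+h^{-2})-V,\qquad U(t)=e^{-itH},\qquad E=\tfrac h2(\la^2-h^{-2}),$$
then
\begin{equation}\label{quasi}
\|(H-E)e_\la\|_{L^2}\le hL^{O(1)} .
\end{equation}

Next we divide up phase space. Fix an integer $J\ge1$ and set
$$\delta=\frac1{2J+2},\qquad R=\lceil h^{-\delta}\rceil,\qquad r_j=R^{-j},\qquad w=r_J\approx h^{\frac12-\delta}.$$
Cover $M$ by finitely many coordinate discs of diameter less than $\iota/10$. Take smooth real functions $\chi$, one compactly supported in each disc, whose squares add up to $1$. Let $\beta\in C_0^\infty(\R^2)$ be real, with $\sum_{m\in\Z^2}\beta(\cdot-m)^2=1$. An \emph{index} $\nu$ consists of a disc and a point $(y_\nu,\eta_\nu)\in w\Z^2\times w\Z^2$. Writing $dV=\varrho^2dy$ in that disc, define $S_\nu:L^2(M)\to L^2(\R^2)$ by
$$S_\nu f=\beta\Bigl(\frac{hD-\eta_\nu}w\Bigr)\Bigl[\beta\Bigl(\frac{\cdot-y_\nu}w\Bigr)\chi\varrho f\Bigr],$$
and discard the indices with $S_\nu=0$. By Plancherel's theorem $\sum_\nu S_\nu^*S_\nu=I$. So for any set $X$ of indices,
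\begin{equation}\label{PX}
P_X=\sum_{\nu\in X}S_\nu^*S_\nu\quad\text{satisfies}\quad0\le P_X\le I,\qquad\|P_Xf\|_{L^2}^2\le\langle P_Xf,f\rangle .
\end{equation}

Lift each disc to the universal cover $\tilde M$ and mark a point in it. The oriented geodesics of $\tilde M$ form a smooth cylinder $\R/\Z\times\R$, with coordinates given by the direction and the signed length of the perpendicular from the marked point. An index with $1/2\le|\eta_\nu|_{g_0}\le2$ determines such a geodesic. For $1\le j\le J$, a \emph{cell of level $j$} is the set of these indices which have a given disc, and whose geodesic lies in a given half-open square of the grid of side $r_j$. There are $O(r_j^{-2})$ nonempty cells of level $j$. If $j<J$, each is the disjoint union of at most $R^2$ cells of level $j+1$, its children. The cells and the operators $P_X$ do not depend on $\xi$.

\begin{proposition}\label{L4}
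Call a cell $Q$ of level $j$ heavy if $\langle P_Qe_\la,e_\la\rangle>h^{-\delta}r_j$, and let $X$ be the union of the heavy cells of all levels. Then $e_\la=f_1+f_2$, where
$$\|f_1\|_{L^4}\le h^{-C_0\delta},\qquad\|f_2\|_{L^2}\le2\langle P_Xe_\la,e_\la\rangle^{1/2}+h,$$
and $C_0$ is an absolute constant.
\end{proposition}

\begin{proposition}\label{return}
Let $T=2L/\kappa$, $k=6/\delta$, and let $p$ be a positive integer. If $A$ is large enough, then outside a set of $\xi$ of probability $O(h^2)$ we have
$$\|P_XU(t_k)\cdots P_XU(t_1)e_\la\|_{L^2}\le h$$
for every $e_\la$, all $t_1,\dots,t_k\in\{T,2T,\dots,pT\}$, every $1\le j\le J$, and every union $X$ of at most $h^\delta/r_j$ cells of level $j$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\e>0$. Consider the closed set of $\phi\in\mathcal G$ for which the integral in \eqref{tail} is at least $\e$ for some eigenfunction with $1/h\le\la\le1/h+1$. By the Borel--Cantelli lemma it suffices to show that this set has probability $O(h^2)$, and by Fubini's theorem we may fix $\phi_0$. Choose $J$ so that $C_0\delta<\e/4$, then $p\ge30Jk^2/\e$, and then $A$. Suppose that $|\xi|\le n$ and that $\xi$ is not in the exceptional set of Proposition \ref{return}.

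Let $X_j$ be the union of the heavy cells of level $j$. Since the masses of the cells of level $j$ add up to at most $1$, there are at most $h^\delta/r_j$ of them. Write $P=P_{X_j}$ and $\mathcal U=e^{iTE}U(T)$, and consider the polynomial
$$q(s)=\operatorname{Re}\bigl\langle\bigl((I-sP)\,\mathcal U\bigr)^pe_\la,e_\la\bigr\rangle .$$
By \eqref{PX}, $|q|\le1$ on $[0,1]$. By \eqref{quasi}, $\mathcal Ue_\la=e_\la+o(1)$, and so
$$q'(0)=-p\langle Pe_\la,e_\la\rangle+o(1).$$
Expand the $p$-th power. Up to a constant of modulus one, each term of degree at least $k$ is a product of the kind in Proposition \ref{return}, followed by contractions. Hence on $[0,1]$, $q$ differs by at most $2^ph$ from its Taylor polynomial of degree $k-1$. Markov's inequality for the derivative of a polynomial now gives $|q'(0)|\le2k^2$. Thus
$$\langle P_{X_j}e_\la,e_\la\rangle\le3k^2/p .$$
Summing over $j$, we find that $\|f_2\|_{L^2}^2\le13Jk^2/p<\e/2$ in Proposition \ref{L4}. If $S$ is any set of area $O(\la^{-2\e})$, then
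$$\|e_\la\|_{L^2(S)}\le|S|^{1/4}\|f_1\|_{L^4}+\|f_2\|_{L^2}\le o(1)+(\e/2)^{1/2}.$$
The domain of integration in \eqref{tail} is such a set, and the volume elements of $g_0$ and $e^{2hV}g_0$ have ratio $1+o(1)$. So the integral is less than $\e$.
\end{proof}

\medskip

The proofs of both propositions start from the reproducing formula used in \cite{SZ2}. Take $0\le\varphi\in C_0^\infty((\iota,2\iota))$ with integral one, and let $\Delta_1$ and $d_1$ be the Laplacian and distance of $e^{2hV}g_0$. The operator $\int\varphi(t)e^{it\la}e^{-it\sqrt{-\Delta_1}}dt$ fixes $e_\la$ and is a contraction on $L^2$ of that metric. By \cite[Lemma 5.1.3]{Sogge}, its kernel is $\la^{1/2}a(x,y)e^{i\la d_1(x,y)}+O(\la^{-\infty})$, where $a$ has bounded derivatives and is supported where $d_1$ is close to $[\iota,2\iota]$. There every derivative of $\la d_1-d/h$ is bounded by $L^{O(1)}$, by \eqref{Vbound}. Consequently
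\begin{equation}\label{K}
e_\la=Ke_\la+O(h^\infty),\qquad Kf(x)=h^{-1/2}\int_Me^{id(x,y)/h}b(x,y)f(y)\,dV(y),
\end{equation}
where $\|K\|_{L^2\to L^2}\le2$, $\|b\|_{C^l}\le L^{O(1)}$, and $b$ is supported in $\{\iota/2\le d\le3\iota\}$.

We also need the action of $P_X$ on oscillating functions. The kernel of $P_X$ is supported within $O(w)$ of the diagonal, so $P_X$ lifts to $\tilde M$. Put $\|c\|_{(l)}=\max_{m\le l}w^m\|c\|_{C^m}$.

\begin{lemma}\label{action}
Let $\rho$ be a real function on $M$ or $\tilde M$ whose derivatives of positive order are bounded near the support of $c$. For any set $X$ of indices and any $N$,
$$P_X(e^{i\rho/h}c)=e^{i\rho/h}\bigl(D_Xc+O(h^{2\delta N}\|c\|_{(N')})\bigr),$$
where $N'$ depends only on $N$ and the error is supported within $O(w)$ of the support of $c$. Here $D_X$ is a differential operator, given locally by $\sum_{|\alpha|\le2N}a_\alpha(w\partial)^\alpha$. The coefficients satisfy $\|a_\alpha\|_{(l)}\lesssim1$, and they vanish unless $(x,d\rho(x))$ is within $O(w)$ of an element of $X$, or of a lift of one.
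\end{lemma}

\begin{proof}
Group the indices according to their disc and to $y_\nu=y_0$. Then $P_X$ is a sum, with bounded overlap, of operators $\beta_1m(hD)\beta_2$. The $\beta_i$ are supported within $O(w)$ of $y_0$, and $m$ within $O(w)$ of the corresponding $\eta_\nu$. The derivatives of order $l$ of all three functions are $O(w^{-l})$. Subtract from $\rho$ its affine part at $y_0$, and substitute $x=y_0+wx'$, $\eta=d\rho(y_0)+w\eta'$. This gives the same problem with $w$ replaced by $1$ and $h$ by $h'=h/w^2\approx h^{2\delta}$, and the new phase again has bounded derivatives. The assertion is now the usual stationary phase expansion of $m(h'D)(e^{i\rho/h'}c)$, whose coefficients are linear in the derivatives of $m$ at $d\rho(x)$; see \cite[\S7.7]{Hormander2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{L4}]
Since $P_Y$ is self-adjoint for every set $Y$ of indices,
$$KP_Yf(x)=h^{-1/2}\bigl\langle f,P_Y\bigl(e^{-id(x,\cdot)/h}\,\overline{b(x,\cdot)}\bigr)\bigr\rangle .$$
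By Lemma \ref{action} this is $O(h^\infty)\|f\|_{L^2}$ unless, at some $y$ with $\iota/2\le d(x,y)\le3\iota$, the unit covector pointing toward $x$ is within $O(w)$ of $Y$. In particular, the indices which belong to no cell contribute $O(h^\infty)$.

Now let $Y$ be the set of indices which belong to a cell, but to no heavy cell, and put $f_1=KP_Ye_\la$. The bound for $f_2=e_\la-f_1$ follows from \eqref{K} and \eqref{PX}. For a cell $Q$ of level $j$ set
$$v_Q=P_{Q\cap Y}e_\la,\qquad u_Q=Kv_Q,\qquad m_Q=\langle v_Q,e_\la\rangle .$$
Then $\|v_Q\|_{L^2}^2\le m_Q\le h^{-\delta}r_j$. The $m_Q$ are additive, and so
\begin{equation}\label{energy}
r_j^{-1}\sum_{Q\text{ of level }j}m_Q^2\le h^{-\delta}.
\end{equation}
Let $\gamma$ be a geodesic in the square of $Q$. Then $v_Q$ is supported in the disc, within $O(r_j)$ of $\gamma$. Also, $u_Q=O(h^\infty)$ except at points within $O(r_j)$ of $\gamma$ and at distance between $\iota/3$ and $4\iota$ ahead of the disc.

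Call two children of the same cell of level $j$ \emph{separated} if their squares are at distance at least $C_1r_{j+1}$, where $C_1$ is a large constant. At a given point, single out the child $Q'$ of $Q$ for which $|u_{Q'}|$ is largest. All but $O(1)$ of the children are separated from it. Hence
$$|u_Q|\lesssim\max_{Q'}|u_{Q'}|+R^2\max_{Q',Q''\text{ separated}}|u_{Q'}u_{Q''}|^{1/2}.$$
Starting from the $O(R^2)$ cells of level $1$ and iterating, we obtain
\begin{equation}\label{broad}
|f_1|^4\lesssim R^{16}\Bigl(\sum_{Q\text{ of level }J}|u_Q|^4+\sum_{Q',Q''\text{ separated}}|u_{Q'}u_{Q''}|^2\Bigr).
\end{equation}
If $Q$ has level $J$, the support of $v_Q$ has area $O(w)$, and so
$$\|u_Q\|_{L^4}^4\le\|u_Q\|_{L^\infty}^2\|u_Q\|_{L^2}^2\le L^{O(1)}h^{-1}w\,m_Q^2\le R^3w^{-1}m_Q^2 .$$
In view of \eqref{energy} and \eqref{broad}, it remains to show that separated children of a cell of level $j$ satisfy
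\begin{equation}\label{bilinear}
\|u_{Q'}u_{Q''}\|_{L^2}^2\le R^Cr_j^{-1}m_{Q'}m_{Q''}+O(h^\infty),
\end{equation}
where, here and in the rest of this proof, $C$ denotes an absolute constant.

Write $r=r_j$ and pick geodesics $\gamma'$, $\gamma''$ in the two squares. We use Fermi coordinates about $\gamma'$, in which the metric is $\Gamma(x)^2dx_1^2+dx_2^2$. In the relevant range of $x_1$, the curve $\gamma''$ is the graph of a function all of whose derivatives are $O(r)$. Up to an error $O(h^\infty)$ we may multiply $u_{Q'}u_{Q''}$ by a cutoff $\zeta$ which is supported within $O(r/R)$ of both geodesics and at least $\iota/4$ ahead of the disc, and which satisfies $\partial_1^l(r\partial_2)^m\zeta=O(R^{l+m})$. Let $y$ and $y'$ be the variables of integration in $u_{Q'}$ and $u_{Q''}$, and absorb the volume element into $b$. By the Minkowski and Cauchy--Schwarz inequalities we may freeze $y_1$ and $y_1'$. It then suffices to prove $\|\mathcal B\|_{L^2\to L^2}^2\le R^C/r$ for
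$$\mathcal BF(x)=h^{-1}\zeta(x)\iint e^{i(d(x,y)+d(x,y'))/h}\,b(x,y)b(x,y')F(y_2,y_2')\,dy_2\,dy_2',$$
where $y_2$ and $y_2'$ range over intervals of length $O(r/R)$ about $\gamma'$ and $\gamma''$.

Let $\vartheta(x,y)=\partial_{x_2}d(x,y)$. Then $\vartheta=O(r)$, $|\partial_{y_2}\vartheta|\approx1$, and the eikonal equation reads $\partial_{x_1}d=\Gamma\sqrt{1-\vartheta^2}$. The geodesics joining $y$ and $y'$ to $x$ are within $O(r/R)$ of $\gamma'$ and $\gamma''$ respectively. So if $C_1$ is large, then for fixed $x$ the values $\vartheta(x,y)$ and $\vartheta(x,y')$ range over two intervals at distance $\gtrsim r/R$.

The kernel of $\mathcal B^*\mathcal B$ is an integral in $x$ with the phase
$$\Phi(x)=d(x,y)-d(x,z)+d(x,y')-d(x,z'),\qquad z_1=y_1,\quad z_1'=y_1'.$$
Put $\tau=|y_2-z_2|+|y_2'-z_2'|$, $\alpha=\vartheta(x,y)-\vartheta(x,z)$ and $\alpha'=\vartheta(x,y')-\vartheta(x,z')$, so that $|\alpha|+|\alpha'|\approx\tau$. By the mean value theorem,
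$$\partial_2\Phi=\alpha+\alpha',\qquad\partial_1\Phi=-\Gamma(\alpha\varsigma+\alpha'\varsigma'),$$
with $\varsigma,\varsigma'=O(r)$ and $|\varsigma-\varsigma'|\gtrsim r/R$. Hence $|\partial_1\Phi|+r|\partial_2\Phi|\gtrsim r\tau/R$. On the other hand, $d(x,y)-(x_1-y_1)$ vanishes to second order at $x_2=y_2=0$, and so $\partial_1^l(r\partial_2)^m\Phi=O(r\tau)$ for all $l$ and $m$. Three integrations by parts in the variables $(x_1,x_2/r)$ therefore bound the kernel by
$$R^Ch^{-2}r\,(1+r\tau/h)^{-3}.$$
Schur's test gives $\|\mathcal B^*\mathcal B\|\lesssim R^C/r$, which proves \eqref{bilinear}.
\end{proof}

\medskip

To prove Proposition \ref{return} we follow spherical waves on $\tilde M$. Fix $y\in\tilde M$ and let $\rho=d(\cdot,y)$. In polar coordinates about $y$ the metric is $d\rho^2+\Theta^2d\theta^2$, where $\Theta=\Theta(y,x)$. Let $\ell(x)$ be the integral of $V$ over the geodesic segment $[y,x]$, and let $\pi_t(x)$ be the point of this segment at distance $t$ from $x$. We use three geometric lemmas, whose proofs are given afterwards.

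\begin{lemma}\label{smooth}
On $\{\rho\ge\iota/4\}$ we have, for every $l\ge1$,
$$|\nabla^l\rho|+|\nabla^l\log\Theta|\lesssim1,\qquad|\nabla^l\ell|\lesssim\|V\|_{C^l}.$$
If $c$ is supported in this region and $l\ge0$, then $\|c\circ\pi_t\|_{(l)}\lesssim\|c\|_{(l)}$, uniformly in $t\ge0$.
\end{lemma}

By an \emph{$r$-tube} we mean a subset of the unit tangent bundle $SM$ obtained by moving a ball of radius $O(r)$ along the geodesic flow for times $O(1)$. Its Liouville measure is $O(r^2)$. The unit vectors within $O(w)$ of the indices of a cell of level $j$ lie in an $r_j$-tube.

\begin{lemma}\label{classical}
Let $\mathcal T_1,\dots,\mathcal T_k$ be $r$-tubes with $w\le r\le1$, and let $0=s_0<s_1<\dots<s_{k+1}$ have gaps at least $T$. Let $\Omega$ be the set of $x\in\tilde M$ with $\rho(x)=s_{k+1}+O(1)$ such that, for $1\le i\le k$, the tangent vector of $[y,x]$ at time $s_i$ projects into $\mathcal T_i$. Then
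$$\int_\Omega\Theta^{-1}\,dV\lesssim r^{2k}.$$
\end{lemma}

For a geodesic segment $\gamma$ in $M$ let $v(\gamma)=\bigl(n\int_\gamma\psi_j\bigr)_{j\le n}$, so that $\int_\gamma V=v(\gamma)\cdot\xi$. The last lemma says that this vector almost determines $\gamma$.

\begin{lemma}\label{count}
Given $\Lambda$ and $k$, the following holds if $A$ is large enough. Let $x,y\in M$, and let $\gamma_1,\dots,\gamma_k$ be geodesic segments of length at most $\Lambda L$. Then there are at most $h^{-k}$ tuples $(\gamma_1',\dots,\gamma_k')$ of geodesics from $y$ to $x$, with lengths in $[1,\Lambda L]$, such that
\begin{equation}\label{near}
\Bigl|\sum_iv(\gamma_i)-\sum_iv(\gamma_i')\Bigr|\le L .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{return}]
Choose $A$ by Lemma \ref{count}, with $\Lambda=2(kp+2)/\kappa$. Put
$$\Psi=i\ell-\tfrac12\log\Theta,\qquad G_y=e^{i\rho/h}e^{\Psi}.$$
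A compactly supported function on $\tilde M$ defines a function on $M$ by summation over the deck group. We call this its periodization. Periodization commutes with $H$ and with $P_X$.

We first reduce matters to initial amplitudes which do not depend on $\xi$. The kernel in \eqref{K} equals $h^{-1/2}G_y(x)\tilde b(x,y)$, with $\|\tilde b\|_{C^l}\le L^{O(1)}$. Expand $\tilde b(\cdot,y)$ in the basis $\psi_m$. The terms with $m>h^{-1/2}$ add up to $O(h^\infty)$. Let $\zeta_0\in C_0^\infty((\iota/4,4\iota))$ be equal to $1$ on $[\iota/2,3\iota]$, and put $c_{m,y}=h^{1/4}\zeta_0(\rho)\psi_m$. We obtain
\begin{equation}\label{superposition}
e_\la=\sum_{m\le h^{-1/2}}\int_Ma_m(y)\,G_yc_{m,y}\,dV(y)+O(h^\infty),\qquad\sum_m\|a_m\|_{L^2}\le h^{-2}.
\end{equation}
These $\psi_m$ have frequency $O(h^{-1/4})$, and $w\le h^{1/4}$. So $\|c_{m,y}\|_{(l)}\lesssim1$ for all $l$.

Now fix $m$, $y$, the times $t_i$, and cells $Q_1,\dots,Q_k$ of level $j$. Write $r=r_j$ and
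$$\Pi=U(T)P_{Q_k}U(t_k)\cdots P_{Q_1}U(t_1).$$
We construct an approximation to $\Pi(G_yc_{m,y})$. Call an amplitude $c(x,\xi)$ \emph{admissible} if it is supported in $\{\rho\ge\iota/4\}$, is a polynomial in $\xi$ of bounded degree, and satisfies
$$\|c(\cdot,\xi)\|_{(l)}\le L^{O(1)}(1+|\xi|)^{O(1)}\qquad\text{for every $l$ and all }\xi\in\mathbb C^{n+1}.$$
Let $\mathcal D=e^{-\Psi}\Delta e^\Psi$. The derivatives of $\Psi$ are affine in $\xi$, and are bounded by Lemma \ref{smooth} and \eqref{Vbound}. Hence admissibility is preserved by $w^2\mathcal D$, by the operators $e^{-\Psi}D_Xe^\Psi$, and by composition with $\pi_t$.

Since $|\nabla\rho|=1$ and $\partial_\rho\Psi=iV-\frac12\Delta\rho$, we have
$$(\partial_t+iH)(G_yc)=G_y\bigl(\partial_t+\partial_\rho-\tfrac{ih}2\mathcal D\bigr)c .$$
Given an admissible $c$ and $0\le t\lesssim L$, set
$$c^{(0)}(t)=c\circ\pi_t,\qquad c^{(\mu+1)}(t)=\frac{ih}2\int_0^t\bigl(\mathcal Dc^{(\mu)}(s)\bigr)\circ\pi_{t-s}\,ds .$$
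Then $c^{(\mu)}(t)$ is $h^{2\delta\mu}$ times an admissible amplitude, and its support lies in that of $c$ moved outward by $t$. If $\xi$ is real and $|\xi|\le n$, then $|G_y|=\Theta^{-1/2}\lesssim1$, and $G_y\sum_{\mu<N}c^{(\mu)}(t)$ solves $(\partial_t+iH)u=0$ up to an error $h^{2\delta N}L^{O(1)}$. For such $\xi$, Lemma \ref{action} gives $P_{Q_i}(G_yc)=G_ye^{-\Psi}D_{Q_i}(e^\Psi c)$, with an error of the same size.

We apply these two steps alternately. All errors are supported in $\{\rho\le\Lambda L\}$, which contains at most $Ce^{C\Lambda L}$ lifts of any point of $M$, with $C$ independent of $N$. If $N$ is large, their periodizations are therefore $O(h^{k+1})$. The operators $U(t)$ and $P_{Q_i}$ are contractions on $L^2(M)$. So Duhamel's formula shows that, for $|\xi|\le n$,
\begin{equation}\label{wkb}
\|\Pi(G_yc_{m,y})-F_y\|_{L^2}\lesssim h^k,\qquad F_y(x)=\sum_{\tilde x}e^{i\rho(\tilde x)/h}\,\Theta(y,\tilde x)^{-1/2}e^{i\ell(\tilde x)}c(\tilde x,\xi).
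\end{equation}
The sum is over the lifts $\tilde x$ of $x$, and $c$ is admissible. By the support properties of the $D_{Q_i}$, the amplitude $c$ is supported in a set $\Omega$ as in Lemma \ref{classical}, which does not depend on $\xi$. Here $s_i=t_1+\dots+t_i$ for $i\le k$, and $s_{k+1}=s_k+T$.

The function $F_y$ is defined for all $\xi$, and we estimate its moments. The lifts $\tilde x$ correspond to the geodesics $\gamma$ from $y$ to $x$ in $M$, and $\ell(\tilde x)=v(\gamma)\cdot\xi$. Write $\alpha_\gamma=\Theta(y,\tilde x)^{-1/2}\mathbf 1_\Omega(\tilde x)$. For any polynomial $\mathcal P$ and any real vector $v$,
$$\E\bigl[e^{iv\cdot\xi}\mathcal P(\xi)\bigr]=e^{-|v|^2/2}\,\E\bigl[\mathcal P(\xi+iv)\bigr].$$
Expand $|F_y(x)|^{2k}$ as a sum over pairs of $k$-tuples $(\gamma_i)$, $(\gamma_i')$. By this formula and admissibility, the expectation of a term is at most
$$L^{O(1)}(1+|v|)^{O(1)}e^{-|v|^2/2}\prod_i\alpha_{\gamma_i}\alpha_{\gamma_i'},\qquad v=\sum_iv(\gamma_i)-\sum_iv(\gamma_i').$$
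There are only $h^{-O(1)}$ terms, so those with $|v|>L$ contribute $O(h^\infty)$. The relation \eqref{near} is symmetric, and by Lemma \ref{count} each tuple is related to at most $h^{-k}$ tuples. Schur's test gives
$$\E|F_y(x)|^{2k}\le L^{O(1)}h^{-k}\Bigl(\sum_\gamma\alpha_\gamma^2\Bigr)^k+O(h^\infty).$$
By Minkowski's inequality and Lemma \ref{classical},
\begin{align*}
\bigl(\E\|F_y\|_{L^2}^{2k}\bigr)^{1/k}&\le\int_M\bigl(\E|F_y(x)|^{2k}\bigr)^{1/k}dV(x)\\
&\le L^{O(1)}h^{-1}\int_\Omega\Theta^{-1}dV+O(h^\infty)\le h^{-2}r^{2k}.
\end{align*}
Chebyshev's inequality now shows that
$$\Bigl(\int_M\|F_y\|_{L^2}^{2k}\,dV(y)\Bigr)^{1/2k}\le h^{-2}r^k$$
outside a set of $\xi$ of probability $O(h^{2k})$. There are $O(h^{-k-1})$ choices of $m$, $j$, the times and the cells. So this bound holds for all of them simultaneously, outside a set of probability $O(h^2)$.

For the remaining $\xi$ with $|\xi|\le n$, \eqref{superposition} and \eqref{wkb} give
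$$\|\Pi e_\la\|_{L^2}\lesssim h^{-4}r^k$$
for every $e_\la$ and every choice of times and cells. If $X$ is a union of at most $h^\delta/r$ cells of level $j$, then $U(T)P_XU(t_k)\cdots P_XU(t_1)$ is a sum of at most $(h^\delta/r)^k$ operators $\Pi$. The norm to be estimated is therefore $O(h^{\delta k-4})=O(h^2)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{smooth}]
Let $u=\Delta\rho=\partial_\rho\log\Theta$, and let $Y=\Theta^{-1}\partial_\theta$. If $\mathcal K$ is the curvature, then $\partial_\rho u=-u^2-\mathcal K$, and comparison gives $\kappa\le u\lesssim1$ on $\{\rho\ge\iota/4\}$. The orthonormal frame $\partial_\rho,Y$ is parallel along rays, and
$$\nabla_Y\partial_\rho=uY,\qquad\nabla_YY=-u\partial_\rho,\qquad[\partial_\rho,Y]=-uY .$$
The last relation implies that, for $l\ge1$ and suitable integers $c_{lm}$,
\begin{equation}\label{commute}
(\partial_\rho+lu)Y^lf=Y^l\partial_\rho f+\sum_{m=1}^{l-1}c_{lm}(Y^mu)\,Y^{l-m}f .
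\end{equation}
For $f=u$ this says that $(\partial_\rho+(l+2)u)Y^lu$ is bounded in terms of $\|\mathcal K\|_{C^l}$ and the $Y^mu$ with $m<l$. Since $u\ge\kappa$, integration along rays from $\rho=\iota/4$ and induction on $l$ show that every $Y^lu$ is bounded. By the Riccati equation, all derivatives of $u$ and of the frame are then bounded. This gives the claim for $\rho$, and shows that $C^l$ norms may be computed with the operators $Y^m\partial_\rho^{m'}$, $m+m'\le l$.

The same integration of \eqref{commute} applies to $f=\log\Theta$ and $f=\ell$, for which $\partial_\rho f$ equals $u$ and $V$. For $f=c\circ\pi_t$ we use \eqref{commute} with $\partial_t+\partial_\rho$ in place of $\partial_\rho$. This operator annihilates $f$, and $\partial_\rho$ commutes with composition with $\pi_t$. We obtain $\|c\circ\pi_t\|_{C^l}\lesssim\|c\|_{C^l}$ for every $l$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{classical}]
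We use two properties of $\Theta$ at large distances. First, $\Theta(z,z')=\Theta(z',z)$. So by Lemma \ref{smooth}, $\Theta(z,z')$ changes by a bounded factor when either point moves a bounded distance. Second, if $z$ lies on $[y,x]$, then
$$\Theta(y,x)\ge\kappa\,\Theta(y,z)\,\Theta(z,x).$$
Indeed, along this segment $\Theta(y,\cdot)$ and $\Theta(z,\cdot)$ solve the same Jacobi equation. At $z$ the first is positive, with derivative at least $\kappa\Theta(y,z)$, while the second vanishes, with derivative $1$.

For $x\in\Omega$, cut $[y,x]$ at the times $(s_i+s_{i+1})/2$, $1\le i<k$. The $i$-th of the $k$ pieces has length $b_i+O(1)$, and its tangent vector at distance $a_i$ from its start projects into $\mathcal T_i$. The numbers $a_i$ and $b_i$ do not depend on $x$, and $a_i,\ b_i-a_i\ge T/2$. For $m=1,2$, let $\mathcal E_i^m\subset\tilde M\times\tilde M$ be the set of pairs obtained from the endpoints of any segment with these two properties by moving each a distance at most $m$. Let $W_i^m=\Theta^{-1}\mathbf 1_{\mathcal E_i^m}$. Averaging over unit balls about the cut points gives
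\begin{equation}\label{chain}
\mathbf 1_\Omega(x)\,\Theta(y,x)^{-1}\lesssim\int W_1^1(y,z_1)W_2^1(z_1,z_2)\cdots W_k^1(z_{k-1},x)\,dz_1\cdots dz_{k-1}.
\end{equation}

When the curvature is at most $-\kappa^2$, two segments whose endpoints are a bounded distance apart are $O(e^{-\kappa t})$ close in $S\tilde M$ at distance $t$ from their ends, up to a bounded shift in time. Since $e^{-\kappa T/2}=h\le r$, there is an $r$-tube $\mathcal T_i'$ with the following property. For $(z,z')\in\mathcal E_i^2$, the segment $[z,z']$ has length $b_i+O(1)$, and its tangent vector at time $a_i$ projects into $\mathcal T_i'$. Therefore, for every $z$,
$$\int W_i^1(z,z')\,dz'\lesssim\int_{B(z,1)}\int W_i^2(z'',z')\,dz'\,dz''\lesssim r^2 .$$
To see the last step, use polar coordinates about $z''$. The double integral is then bounded by a constant times the Liouville measure of the set of vectors which lie in $\mathcal T_i'$ at time $a_i$, and this measure is invariant under the flow. Integrating \eqref{chain} in $x,z_{k-1},\dots,z_1$, in that order, proves the lemma.
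\end{proof}

\begin{proof}[Proof of Lemma \ref{count}]
Assume that $A\ge12$ and put $\e_0=n^{-1/6}$. We first show that \eqref{near} forces every $\gamma_i'$ to lie within $\e_0$ of $\Sigma=\gamma_1\cup\dots\cup\gamma_k$. Suppose that a point of some $\gamma_i'$ is farther away. Take a bump function $0\le f\le1$, supported in the ball of radius $\e_0$ about this point and equal to $1$ on the ball of half the radius, with $\|f\|_{H^4}\lesssim\e_0^{-4}$. Let $\mu$ be the sum of the arclength measures on the $\gamma_i'$, minus the sum of those on the $\gamma_i$. Then $\mu(f)\ge\e_0/2$. Let $f_0$ be the projection of $f$ onto the span of $\psi_0,\dots,\psi_n$. By \eqref{near}, $|\mu(f_0)|\lesssim L/n$. By the Sobolev inequality and Weyl's law,
$$\|f-f_0\|_{L^\infty}\lesssim\|f-f_0\|_{H^2}\lesssim n^{-1}\e_0^{-4}.$$
Since $\mu$ has total variation $O(L)$, we get $\e_0\lesssim Ln^{-1}\e_0^{-4}$. This says that $n^{1/6}\lesssim L$, which is false.

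It now suffices to show that at most $1/h$ geodesics $\gamma$ from $y$ to $x$, with lengths in $[1,\Lambda L]$, lie within $\e_0$ of $\Sigma$. Cut $\Sigma$ into $O(L)$ geodesic pieces of length at most $\iota$. Each piece gives two complete unit speed geodesics, which start at its midpoint in the two directions along it. Call these the \emph{models}.

Let $t_0$ be a time in the domain of $\gamma$, and take an interval of length $\iota$ in this domain which contains $t_0$. One of the pieces is within $\e_0$ of $\gamma(t)$ for a set of $t$ in this interval of measure $\gtrsim1/L$. So it is within $\e_0$ of $\gamma$ at two such times $t$ and $t'$, with $t'-t\gtrsim1/L$. All of this takes place in an embedded convex ball. Hence $\dot\gamma(t)$ is within $O(L\e_0)$ of a unit vector tangent to the piece. The geodesic flow expands distances at a bounded exponential rate, and $L\e_0\le L^{-A/12}$. It follows that $\gamma(t_0+s)$ is within $2\iota$ of the position of one of the models at time $s$, for
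$$0\le s\le\tau=cA\log L,$$
where $c>0$ depends only on $\mathcal G$.

Record such a model for each of the times $t_0=0,\tau,2\tau,\dots$, and record the length of $\gamma$ to within $\iota$. Two geodesics from $y$ to $x$ with the same record stay within $5\iota$ of each other. They are therefore homotopic with fixed endpoints, and in negative curvature they must coincide. For small $h$, the number of records is at most
$$(L^2)^{\Lambda L/\tau+2}=L^4\exp\bigl(2\Lambda L/(cA)\bigr).$$
This is less than $e^L=1/h$ once $A\ge4\Lambda/c$.
\end{proof}

\medskip

We close by comparing the argument with earlier work and noting its limits.

\begin{itemize}

\item In \cite{SZ1,SZ2} the kernel \eqref{K} is estimated by its supremum. Here its phase is retained and is propagated for an arbitrarily large multiple of $\log\la$. Proposition \ref{L4} is a form of the microlocal Kakeya--Nikodym estimate of Blair and Sogge \cite{BS1}. The proof given above combines H\"ormander's bilinear argument \cite{Hormander1} with the decomposition of Bourgain and Guth \cite{BG}.

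\item WKB expansions for such long times are due to Anantharaman \cite{A}; see also \cite{AN}. There the contributions of different geodesics are added in absolute value. In Proposition \ref{return} they are added in $\ell^2$. This is the diagonal approximation of the physics literature \cite{Berry2}, and Lemma \ref{count} is what justifies it. Random perturbations in negative curvature were used by Eswarathasan and Rivi\`ere \cite{ER} and by Ingremeau and Vogel \cite{IV}. Their perturbations depend on $h$, whereas in Theorem \ref{main} one smooth metric serves for all frequencies. The use of Markov's inequality is borrowed from the polynomial method in complexity theory \cite{BBCMW}.

\item The cells in Proposition \ref{return} are summed by the triangle inequality, which works for up to about $r^{-1}$ of them. This is exactly what the planar $L^4$ estimate requires, with no margin. For that reason the argument is confined to surfaces and does not remove the $\e$ from Corollary \ref{cor}. It gives no bound for $\|e_\la\|_{L^\infty}$, and it does not apply to a prescribed metric, such as one of constant curvature.

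\end{itemize}

\end{document}
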